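\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{hypo}{Assumption}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\PP}{{\bf P}}
\newcommand{\T}{{\bf T}}
\newcommand{\F}{{\cal F}}
\newcommand{\Conf}{{\rm Conf}}
\newcommand{\Rel}{{\rm Rel}}
\newcommand{\pdeg}{\mathop{\rm pardeg}\nolimits}
\newcommand{\pf}{\noindent{\it PROOF: }}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\leftline{Running head: {\bf Schlesinger Equations with Generic Exponents}}
\vskip 0.5cm
\centerline{\Large\bf The Schlesinger Equations with Generic Exponents:}
\vskip 0.3cm
\centerline{\Large\bf Non-Existence of Algebraic Solutions in Every Rank}
\vskip 0.7cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

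\noindent{\bf Abstract:} The Schlesinger equations are considered in arbitrary
rank and with any number of poles, for diagonalizable residues one of which has
simple spectrum. Suppose that $1$ and the differences of the exponents are
linearly independent over $\Q$, and that at least four residues are not scalar.
It is proved that every solution then has infinitely many branches, so that no
solution is algebraic. If all the residues have simple spectrum, the same holds
along every algebraic curve on which the cross-ratios of the poles are not
constant. The proof deforms the exponents of a hypothetical algebraic solution
until its monodromy becomes reducible, and concludes by induction on the rank.

\section{Introduction}

The Schlesinger equations for $N\times N$ matrices $A_1,\dots,A_n$ are
\begin{equation}\label{SCH}
dA_i=-\sum_{j\neq i}[A_i,A_j]\,d\log(t_i-t_j),\qquad i=1,\dots,n .
\end{equation}
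They describe the deformations which preserve the monodromy of the Fuchsian
system
\begin{equation}\label{FUCHS}
\frac{d\Psi}{dx}=\sum_{i=1}^n\frac{A_i}{x-t_i}\,\Psi,\qquad
A_\infty:=-\sum_{i=1}^nA_i
\end{equation}
(see \cite{JMU}). For $N=2$ they give the sixth Painlev\'e equation ($n=3$) and
the Garnier systems ($n>3$). The solutions are meromorphic on the universal
covering of
$$\Conf_n=\{t\in\C^n:\ t_i\neq t_j\hbox{ for }i\ne j\}.$$
The eigenvalues of the residues, called {\it exponents}, do not depend on $t$.
They are the parameters of the equations.

A solution is called {\it finitely branched} if it has finitely many branches up
to simultaneous conjugation. Algebraic solutions are finitely branched. Their
determination is a classical problem; see \cite{DM2} and \cite[\S2]{Litt}. The
first question is whether they exist at all when the parameters are generic. This
question concerns {\it every} initial condition, so the transcendence of a general
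solution does not answer it. In rank two the answer is contained in the known
classifications. To our knowledge it was open in arbitrary rank. It is answered
here under the following explicit condition.

\begin{hypo}\label{hyp}
The matrices $A_1,\dots,A_n,A_\infty$ are diagonalizable and $A_\infty$ has simple
spectrum. If $\theta_{i,1},\theta_{i,2},\dots$ are the distinct eigenvalues of
$A_i$, then the numbers
$$1,\qquad \theta_{i,a}-\theta_{i,1}\quad(i=1,\dots,n,\infty;\ a\geq2)$$
are linearly independent over $\Q$.
\end{hypo}

The multiplicities of the eigenvalues of $A_1,\dots,A_n$ are arbitrary. Before
the results are stated, the known cases are recalled.

\subsection{A Review of Algebraic Solutions}

The analytic continuation of a solution is given by an action of the pure braid
group on the monodromy data. Algebraic solutions yield finite orbits
\cite{DM1,Cousin}.

\medskip
$\diamond$) [{\bf Rank two, four poles}:] After the work of Dubrovin and Mazzocco
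\cite{DM1}, Boalch \cite{Boalch} and others, the finite orbits were listed by
Lisovyy and Tykhyy \cite{LT}. Some of them move in continuous families, but the
exponents always satisfy linear relations.

\medskip
$\diamond$) [{\bf Rank two, more poles}:] Cousin and Moussard \cite{CM} treated
reducible monodromy, and Tykhyy \cite{Tykhyy} the case of five poles. Lam,
Landesman and Litt \cite{LLL} classified the finite orbits with Zariski dense
monodromy and a local monodromy of infinite order. Bronstein and Maret \cite{BM}
proved Tykhyy's conjecture for any number of poles. These works use facts special
to $SL_2$.

\medskip
$\diamond$) [{\bf Higher rank}:] Dubrovin and Mazzocco \cite{DM2} studied the
reductions of (\ref{SCH}) caused by special monodromy groups. Many finite orbits
are obtained from finite groups, rigid systems, middle convolution \cite{Katz} and
equations of Knizhnik--Zamolodchikov type (see \cite{Negami} for recent work).
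There is a general theorem of Landesman and Litt \cite{LL} for rank less than
$\sqrt{g+1}$ on a surface of genus $g$. It gives no information on the sphere.

\subsection{Results of the Paper}

Let $M_1,\dots,M_n,M_\infty\in GL_N(\C)$ satisfy $M_1\cdots M_nM_\infty=I$. These
monodromy data are called {\it generic} if the $M_i$ are diagonalizable,
$M_\infty$ has simple spectrum, and the ratios
$$\lambda_{i,a}/\lambda_{i,1}\qquad(i=1,\dots,n,\infty;\ a\geq2)$$
are multiplicatively independent. Here $\lambda_{i,1},\lambda_{i,2},\dots$ are the
distinct eigenvalues of $M_i$. Under Assumption \ref{hyp} the system
(\ref{FUCHS}) is non-resonant, so $M_i$ is conjugate to
$\exp(2\pi\sqrt{-1}A_i)$ and the data are generic. There are three results.

\medskip
{\bf 1)} The finite orbits of generic data are determined in every rank.

\begin{teo}\label{teo1}
Generic monodromy data have a finite orbit under the pure braid group if and only
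if at most three of $M_1,\dots,M_n,M_\infty$ are non-scalar. Hence, if Assumption
\ref{hyp} holds and at least four of $A_1,\dots,A_n,A_\infty$ are non-scalar, no
solution of (\ref{SCH}) is finitely branched. In particular, none is algebraic.
\end{teo}

{\bf 2)} For residues with simple spectrum, a single algebraic curve of positions
of the poles already produces infinitely many branches.

\begin{teo}\label{teo2}
Let $N\geq2$, let $S$ be a smooth connected algebraic curve and let
$t:S\to\Conf_n$ be a morphism. Consider generic monodromy data. Suppose that $M_i$
has simple spectrum at four of the poles $t_1,\dots,t_n,\infty$, and that the
cross-ratio of these four poles is not constant on $S$. Then the orbit of the data
under $\pi_1(S)$ is infinite. Hence a solution of (\ref{SCH}) with these data,
holomorphic at a point of $t(S)$, is not algebraic along $S$.
\end{teo}

{\bf 3)} Both theorems are deduced from a degeneration result, Proposition
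\ref{prop1}. From a finite orbit of generic data it produces a finite orbit of
{\it reducible, indecomposable} data, whose two diagonal blocks are again generic.

\medskip
The classification for special exponents is not attempted here. Spectral types in
which no residue has simple spectrum are not covered either; for some of them the
conclusion of Theorem \ref{teo1} fails (Section \ref{EX}).

Several ideas in the proof come from earlier work. The deformation of a local
system to a variation of Hodge structure is due to Simpson and Mochizuki
\cite{Sim1,Mo1}, and Hodge theory is applied to finite orbits in \cite{LL,LLL}.
Variation of parabolic weights up to a wall is a standard device
\cite{Thaddeus,Sim3,Shu}. The additional point here is that the Hodge
decomposition selects a direction in the space of exponents. Along it the Higgs
field remains admissible, the orbit remains finite, and a wall of reducibility is
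always reached. Other sources are indicated where they are used.

\medskip
The sections have the following content.

- Section \ref{REV}: monodromy data, the braid group, and the facts needed on
harmonic bundles.

- Section \ref{STAT}: statement of Propositions \ref{prop1} and \ref{prop2}.

- Section \ref{DEF}: proof of Proposition \ref{prop1}, by a deformation of the
exponents at infinity.

- Section \ref{EXT}: proof of Proposition \ref{prop2}, by a computation with
braids.

- Section \ref{END}: proof of the two theorems.

- Section \ref{EX}: examples.

- Appendix I: analytic dependence of the monodromy on the deformation.

- Appendix II: passage from one generic set of exponents to a Zariski open set.

\section{Review of Monodromy Data and Harmonic Bundles}\label{REV}

\subsection{Monodromy data}

Let $\Sigma=\C\setminus\{t_1,\dots,t_n\}$, with base point near $+\infty$. Its
fundamental group $\F$ is free on standard loops $\gamma_1,\dots,\gamma_n$. Put
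$\gamma_\infty=(\gamma_1\cdots\gamma_n)^{-1}$. Monodromy data are conjugacy
classes of representations $\rho:\F\to GL_N(\C)$, with $M_i=\rho(\gamma_i)$.

We say that $\rho$ has {\it type} $m=(m_{i,a})$ if every $M_i$ is diagonalizable,
with distinct eigenvalues $\lambda_{i,a}$ of multiplicities $m_{i,a}$. It is
always assumed that $m_{\infty,a}=1$. For an integer vector $k=(k_{i,a})$ write
$\lambda^k=\prod\lambda_{i,a}^{k_{i,a}}$, and put
$$\Rel(\lambda)=\{k:\lambda^k=1\},\qquad \T_m=\{\lambda:\lambda^m=1\}.$$
The eigenvalues of $\rho$ lie in the connected torus $\T_m$. Call $k$
{\it balanced} if $\sum_ak_{i,a}$ does not depend on $i$. The multiplicities of
the $\lambda_{i,a}$ in a subquotient of $\rho$ form a balanced vector, whose
entries at $\infty$ are $0$ or $1$. Taking determinants shows that it belongs to
$\Rel(\lambda)$.

\begin{lemma}\label{gen}
A generic $\rho$ is irreducible, and after multiplication by a character of $\F$
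it satisfies $\Rel(\lambda)=\Z m$. Conversely, $\Rel(\lambda)=\Z m$ implies that
$\rho$ is generic.
\end{lemma}

\pf Genericity means that no non-zero relation has $\sum_ak_{i,a}=0$ for all $i$.
This gives the converse. Let $\rho$ be generic and let $k$ be a balanced relation
with sum $\kappa$. Then $Nk-\kappa m=0$, and $k\in\Z m$ because $m_{\infty,a}=1$.
So $\rho$ is irreducible. Now multiply $M_1,\dots,M_n$ by numbers algebraically
independent over $\Q(\lambda)$, and $M_\infty$ by the inverse of their product.
Every relation among the new eigenvalues is balanced, and is a relation among the
old ones. \qed

\subsection{Analytic continuation of a branch}

The braid group acts on $\F$ by the automorphisms
$$(\gamma_j,\gamma_{j+1})\mapsto(\gamma_j\gamma_{j+1}\gamma_j^{-1},\gamma_j),$$
which fix $\gamma_\infty$. Let $P_n=\pi_1(\Conf_n)$ be the pure braid group. The
branches of a solution of (\ref{SCH}) with data $\rho$ have data $\rho\circ\varphi$,
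$\varphi\in P_n$ \cite{DM1,Cousin}. So the statements on solutions in Theorems
\ref{teo1} and \ref{teo2} follow from those on orbits. Multiplication by a
character does not change the size of an orbit.

A {\it base} is a smooth connected quasi-projective variety $S$ with a morphism
$t:S\to\Conf_n$. Let $\Gamma_S\subset P_n$ be the image of $\pi_1(S)$. We say that
$\rho$ is {\it $S$-fixed} if $\rho\circ\varphi\simeq\rho$ for all
$\varphi\in\Gamma_S$. The letter $\cal C$ denotes one of the following classes of
bases:

\smallskip
(a) the connected finite \'etale coverings of $\Conf_n$;

(b) the curves on which the cross-ratio of four given poles is not constant.
\smallskip

\noindent Each class is stable under connected finite \'etale coverings and under
conjugation by field automorphisms of $\C$. Data with finite $\Gamma_S$-orbit
become fixed on a finite \'etale covering of $S$. Put
$$U_S=\{(x,\sigma)\in\C\times S:\ x\neq t_i(\sigma),\ i=1,\dots,n\}.$$
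This is a fibration over $S$ with fibre $\Sigma$.

\begin{lemma}\label{ext}
An irreducible $\rho$ of type $m$ is $S$-fixed if and only if it extends to a
local system on $U_S$.
\end{lemma}

\pf The continuous section $x=1+\sum|t_i|$ gives
$\pi_1(U_S)=\F\rtimes\pi_1(S)$. So an extension provides the required
isomorphisms. Conversely, let $\rho\circ\varphi=g_\varphi\rho g_\varphi^{-1}$. The
matrix $g_\varphi$ is unique up to a scalar and commutes with $M_\infty$.
Normalize it to be $1$ on the first eigenline of $M_\infty$. Then
$\varphi\mapsto g_\varphi$ is a homomorphism, and it defines the extension. \qed

\subsection{Harmonic bundles}

A parabolic bundle $E$ on $(\PP^1;t_1,\dots,t_n,\infty)$ has flags at the poles,
with weights $w_{i,a}\in[0,1)$. Its degree $\pdeg E$ is $\deg E$ plus the sum of
the weights, with multiplicities. A metric on $E|_\Sigma$ is {\it adapted} if, in
a local coordinate $z$ at each pole and a frame compatible with the flag, it is
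mutually bounded with ${\rm diag}(|z|^{2w_{i,a}})$. A {\it Higgs bundle} on
$\Sigma$ will mean a pair $(E,\Phi)$ with $\pdeg E=0$ and $\Phi$ strongly
parabolic. The last condition says that $|\Phi/dz|=O(|z|^{\epsilon-1})$ in an
adapted metric, for some $\epsilon>0$. The pair is {\it stable} if all non-zero
proper $\Phi$-invariant subbundles have negative degree. It is {\it graded} if
$E=\bigoplus E^p$ as a parabolic bundle and $\Phi$ lowers $p$ by one.

The following published results are used.

\medskip
{\bf (H1)} \cite{Sim1} A stable Higgs bundle has an adapted metric $h$ with
$F_h+[\Phi,\Phi^*]=0$. Up to a constant, it is the only solution which induces the
given parabolic structure. The connection $D=\bar\partial+\partial_h+\Phi+\Phi^*$
is flat and irreducible, and its local monodromies are diagonalizable with
eigenvalues $\exp(-2\pi\sqrt{-1}w_{i,a})$. Every irreducible representation with
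such local monodromies comes from a unique stable Higgs bundle. Graded Higgs
bundles correspond to polarized complex variations of Hodge structure, and their
grading is $h$-orthogonal.

\medskip
{\bf (H2)} \cite{Sim1} If $\Pi$ is the $h$-orthogonal projector onto a
$\Phi$-invariant subbundle $E'$, then
$$\int_\Sigma\bigl(|\bar\partial\Pi|^2+|[\Phi,\Pi]|^2\bigr)=-c_0\pdeg E'$$
with a universal constant $c_0>0$. In the graded case the Schwarz lemma for period
maps bounds $|\Phi|_h$, measured in the Poincar\'e metric of $\Sigma$, by a
constant which depends only on $N$ (see also \cite{De2}).

\medskip
{\bf (H3)} \cite[Chapter 10]{Mo1} Let $(E,\Phi)$ be stable, with weights for which
semistability implies stability. As $c\to0^+$, the monodromy of $(E,c\Phi)$
converges up to conjugation, and the limit underlies a polarized complex variation
of Hodge structure.

\medskip
{\bf (H4)} \cite{Mo1,Mo2} Let $X$ be smooth and projective, let $L$ be ample, and
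let $U\subset X$ be the complement of a simple normal crossing divisor. An
irreducible local system on $U$ has a tame pure imaginary pluriharmonic metric.
This metric defines a $\mu_L$-stable regular filtered Higgs bundle on $X$ whose
parabolic characteristic numbers vanish:
\begin{equation}\label{chern}
\hbox{par-}c_1\cdot L^{\dim X-1}=0,\qquad \hbox{par-ch}_2\cdot L^{\dim X-2}=0 .
\end{equation}
Conversely, a $\mu_L$-stable regular filtered Higgs bundle satisfying
(\ref{chern}) has a pluriharmonic metric inducing its filtration, and so defines a
local system on $U$. These constructions commute with restriction to a curve which
meets the divisor transversally at smooth points.

\section{Degeneration to Reducible Monodromy}\label{STAT}

\begin{prop}\label{prop1}{\rm[{\bf Degeneration}]}
Let $N\geq2$. Suppose that some generic data of type $m$ have a finite orbit over
some base of the class $\cal C$. Then there are a base $S\in\cal C$ and an
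$S$-fixed representation of type $m$ of the form
\begin{equation}\label{eta}
\eta(\gamma)=\begin{pmatrix}V_1(\gamma)&b(\gamma)\\0&V_2(\gamma)\end{pmatrix},
\qquad \eta(\gamma_\infty)\hbox{ diagonal},\qquad b\not\equiv0 .
\end{equation}
The blocks $V_1,V_2$ are irreducible. Their multiplicity vectors $\alpha,\beta$
and the eigenvalues $\lambda$ of $\eta$ satisfy
\begin{equation}\label{rel}
\Rel(\lambda)=\Z\alpha\oplus\Z\beta .
\end{equation}
Moreover, $V_1$ and $V_2$ are generic and $S$-fixed.
\end{prop}

\begin{prop}\label{prop2}{\rm[{\bf Extensions of systems with three poles}]}
Let $n\geq3$. Let $\eta$ be of type $m$, of the form (\ref{eta}) with irreducible
blocks, and let (\ref{rel}) hold. Suppose that no $\eta(\gamma_i)$ is scalar, and
that each of $V_1,V_2$ is non-scalar at no more than three of the $n+1$ poles.
Then the $P_n$-orbit of the conjugacy class of $\eta$ is infinite.
\end{prop}

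\noindent{\bf Plan of the proofs:} For Proposition \ref{prop1}, the fixed data are
first replaced by a non-unitary variation of Hodge structure. The exponents at
infinity are then moved along a straight line until its Higgs bundle ceases to be
stable. Proposition \ref{prop2} is elementary and independent of Section
\ref{DEF}.

\section{Proof of Proposition \ref{prop1}. A Deformation of the Exponents at
Infinity}\label{DEF}

\subsection{The initial point}

The following lemma is proved in Appendix II.

\begin{lemma}\label{open}
Under the hypothesis of Proposition \ref{prop1}, there are $S\in\cal C$ and a
non-empty Zariski open set $\T^\circ\subset\T_m$ such that every
$\lambda\in\T^\circ$ is the vector of eigenvalues of an $S$-fixed representation
of type $m$.
\end{lemma}

Choose $\lambda=\exp(-2\pi\sqrt{-1}\,w)\in\T^\circ$, with $w_{i,a}\in(0,1)$, such
that:

\smallskip
i) the $w_{i,a}$ satisfy no algebraic relation over $\Q$ other than those implied
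by the integer value of $m\cdot w$;

ii) $|\lambda_{i,a}-1|<1/n$ for $i\neq\infty$, and $|\lambda_{\infty,1}-1|>1$.
\smallskip

\noindent This is possible. Condition ii) defines a non-empty open subset of the
compact torus of $\T_m$, since $N\geq2$. That torus is Zariski dense, and the
points satisfying i) are dense in it.

By i), $\Rel(\lambda)=\Z m$. So all representations of type $m$ with these
eigenvalues are irreducible, and semistability implies stability. By ii) none of
them is unitary, for a unitary one would satisfy
$\|M_\infty^{-1}-I\|\leq\sum_{i=1}^n\|M_i-I\|<1$.

\begin{lemma}\label{pert}
Let $(E,\Phi)$ be a stable Higgs bundle with weights $w$ and $S$-fixed monodromy.
Let $c\in\C^*$, and let $w'$ be real, close enough to $w$, with
$m\cdot w'=m\cdot w$. Then $(E,c\Phi)$, with the same flags and the weights $w'$,
has $S$-fixed monodromy.
\end{lemma}

\pf Extend the monodromy to $U_S$ by Lemma \ref{ext}. Choose a smooth projective
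$X\supset\PP^1\times S$ in which the complement of $U_S$ has simple normal
crossings. By (H4) there is a stable filtered Higgs bundle on $X$ which satisfies
(\ref{chern}) and restricts to $(E,\Phi)$ on the fibre. Its weights form a real
vector $y=(w,w^{\rm v})$. Here $w$ belongs to the $n+1$ horizontal boundary
components and $w^{\rm v}$ to the others. On each of the latter, represent the
weights in an interval of length one whose ends are not weights.

Keep the bundle, the flags and the Higgs field fixed, and let $y$ vary slightly.
The parabolic degree of a saturated subsheaf is an integer plus one of finitely
many linear forms in $y$. So the negative degrees stay away from zero, and
stability persists. The same holds on the fibre.

The left sides of (\ref{chern}) are polynomials in $y$ with rational coefficients
\cite[Chapter 3]{Mo1}. They therefore vanish on the Zariski closure $Y$ of $y$
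over $\Q$. By i), $Y$ dominates the affine space $\{w':m\cdot w'=m\cdot w\}$. Since
$y$ is a generic point of $Y$ over $\Q$, it is a smooth point at which this
projection is a submersion. Since $y$ is real, every real $w'$ near $w$ in that
space lifts to a real point $y'\in Y$ near $y$.

With the weights $y'$, and the Higgs field multiplied by $c$, the filtered Higgs
bundle is stable and satisfies (\ref{chern}). By (H4) it gives a local system on
$U_S$. By the uniqueness in (H1), its restriction to $\Sigma$ is the monodromy in
the statement. Lemma \ref{ext} concludes the proof. \qed

Take an $S$-fixed representation with eigenvalues $\lambda$, and apply Lemma
\ref{pert} with $w'=w$ and $c\to0^+$. The limit in (H3) has type $m$ and
eigenvalues $\lambda$, so it is irreducible. Its character is
$\Gamma_S$-invariant, so it is $S$-fixed. From now on $(E,\Phi)$ denotes the Higgs
bundle of this limit, and $h$ its harmonic metric. It is stable and graded, and
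$\Phi\neq0$ because the monodromy is not unitary.

\subsection{The deformation}

Choose $p_0$ such that both
$$E^-=\bigoplus_{p<p_0}E^p,\qquad E^+=\bigoplus_{p\geq p_0}E^p$$
are non-zero. The subbundle $E^-$ is $\Phi$-invariant. Let $\nu={\rm rank}(E^-)/N$,
and let $Q$ be the trace-free endomorphism equal to $1-\nu$ on $E^-$ and to $-\nu$
on $E^+$. Each weight at $\infty$ belongs to one of $E^\pm$. Let $v_{\infty,a}$ be
the corresponding eigenvalue of $Q$, and put $v_{i,a}=0$ for $i\neq\infty$. The
vector $v$ is rational, and $m\cdot v=0$.

For $s\geq0$, let $E(s)$ be the parabolic extension of $E|_\Sigma$ for which the
metric
\begin{equation}\label{metric}
h\,(1+|x|^2)^{-sQ}
\end{equation}
is adapted. Its weights are $w+sv$ modulo integers, and its degree is zero. In the
metric (\ref{metric}), the norm of the component $E^+\to E^-$ of $\Phi$ is
multiplied by $(1+|x|^2)^{-s/2}\leq1$. There is no component $E^-\to E^+$, and the
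other components keep their norms. Hence {\it $(E(s),\Phi)$ is a graded, strongly
parabolic Higgs bundle for every $s\geq0$}. This includes the values of $s$ at
which two weights cross.

Stability can be tested on graded invariant subbundles. Indeed, for any invariant
subbundle, the associated graded for the filtration $\bigoplus_{p\leq q}E^p$ is
invariant, and its saturation has at least the same degree. Let $E'$ be a non-zero
proper graded invariant subbundle, and let $\alpha$ be the vector of
multiplicities of its weights at $s=0$. Its degree in $E(s)$ is
\begin{equation}\label{deg}
\pdeg_sE'=\deg E'+\alpha\cdot(w+sv).
\end{equation}
The values at $s=0$ form a closed discrete set of negative numbers. There are
finitely many slopes $\alpha\cdot v$, and the slope of $E^-$ is positive. Hence
there is a first $s_*\in(0,\infty)$ at which some $E'$ has degree zero. Fix this
$E'$ and its vector $\alpha$, and put $\beta=m-\alpha$.

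For $0\leq s<s_*$ the Higgs bundle $(E(s),\Phi)$ is stable. Let $h_s$, $D_s$ and
$\rho_s$ be its harmonic metric, flat connection and monodromy. The next lemma is
proved in Appendix I.

\begin{lemma}\label{anal}
For every $\gamma\in\F$, the function ${\rm Tr}\,\rho_s(\gamma)$ is real analytic
on $0<s<s_*$.
\end{lemma}

By Lemma \ref{pert}, $\rho_s$ is $S$-fixed for small $s$. So for
$\varphi\in\Gamma_S$ the analytic function
${\rm Tr}\,\rho_s(\varphi\gamma)-{\rm Tr}\,\rho_s(\gamma)$ vanishes identically.
Since $\rho_s$ is irreducible, {\it it is $S$-fixed for all $s<s_*$}.

\subsection{The limit at the wall}

$\diamond$ {\bf The eigenvalues.} Put $\lambda^*=\exp(-2\pi\sqrt{-1}(w+s_*v))$. By
(\ref{deg}), $\alpha$ and $\beta$ lie in $\Rel(\lambda^*)$, and
$$s_*=-\frac{\deg E'+\alpha\cdot w}{\alpha\cdot v}.$$
If $k\in\Rel(\lambda^*)$, it follows that
$$\Bigl(k-\frac{k\cdot v}{\alpha\cdot v}\,\alpha\Bigr)\cdot w\in\Q .$$
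By i), $k=p\alpha+q\beta$ with $p,q\in\Q$. At $\infty$, the vectors $\alpha$ and
$\beta$ are the indicators of two complementary non-empty sets. So $p,q\in\Z$, and
(\ref{rel}) holds for $\lambda^*$.

The $\lambda^*_{\infty,a}$ are distinct. Otherwise some $p\alpha+q\beta$ would have
only two non-zero entries, $1$ and $-1$, both at $\infty$. This forces $N=2$ and
$\alpha=\beta$ at all finite poles. Then $M_1,\dots,M_n$ are scalar for the type
$m$, against irreducibility. At the finite poles the eigenvalues have not moved.

\medskip
$\diamond$ {\bf The monodromy.} On the universal covering of $\Sigma$, take a
$D_s$-flat frame which is $h_s$-orthonormal at the base point. By the bound on
$|\Phi|_{h_s}$ in (H2), the matrix of $h_s$ and its inverse are bounded on compact
sets, uniformly in $s$. In particular the matrices $\rho_s(\gamma_i)^{\pm1}$ are
bounded (this is the compactness argument of \cite{De2}). Along a sequence
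$s\to s_*$ we get $\rho_s\to\rho_*$. The identities
$\prod_a(M_i-\lambda_{i,a})=0$ and the characteristic polynomials pass to the
limit. So $\rho_*$ has type $m$ and eigenvalues $\lambda^*$.

Let $\Pi_s$ be the $h_s$-orthogonal projector onto $E'$. It is self-adjoint and
$\pdeg_sE'\to0$, so (H2) gives $\|D_s\Pi_s\|_{L^2}\to0$. In the flat frames, the
matrices $\Pi_s$ are locally bounded and $d\Pi_s\to0$ in $L^2_{\rm loc}$. By the
Poincar\'e inequality a subsequence converges in $L^2_{\rm loc}$ to a constant
matrix. This matrix is a projector of the same rank as $E'$, and it commutes with
$\rho_*$.

Thus $\rho_*$ decomposes. By (\ref{rel}), a non-zero subquotient has multiplicity
vector $\alpha$, $\beta$ or $m$. Therefore
$$\rho_*=V_1\oplus V_2,$$
with $V_1$, $V_2$ irreducible, of multiplicity vectors $\alpha$, $\beta$. A relation
$p\alpha+q\beta$ which involves only eigenvalues of $V_1$ has $q=0$, as one sees at
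$\infty$. So $V_1$ is generic by Lemma \ref{gen}, and likewise $V_2$.

\subsection{The non-split limit}

The last step is an analytic form of Ribet's lattice argument \cite{Ribet}. After
a convergent change of basis, $\rho_s(\gamma_\infty)$ is diagonal and
$$\rho_s=\begin{pmatrix}a_s&b_s\\c_s&d_s\end{pmatrix},\qquad
a_s\to V_1,\quad d_s\to V_2,\quad b_s\to0,\quad c_s\to0 .$$
Since $\rho_s$ is irreducible, $\varepsilon_s=\max_i\|b_s(\gamma_i)\|$ is positive.
Conjugation by a block scalar matrix replaces $(b_s,c_s)$ by
$(b_s/\varepsilon_s,\varepsilon_sc_s)$. After this conjugation, a subsequence of
$\rho_s$ converges to a representation $\eta$ of the form (\ref{eta}). It has type
$m$ and eigenvalues $\lambda^*$.

Every $\eta$-invariant subspace is a coordinate subspace, because
$\eta(\gamma_\infty)$ has simple spectrum. A decomposition of $\eta$ would thus be
the one into the two blocks, which $b\neq0$ excludes. So the graph which joins $j$
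and $k$ whenever $\eta(\gamma)_{jk}\neq0$ for some $\gamma$ is connected.

Let $\varphi\in\Gamma_S$ and $\rho_s\circ\varphi=g_s\rho_sg_s^{-1}$. The matrix
$g_s$ is diagonal, with entries $g_{s,j}$, and we take $g_{s,1}=1$. If
$\eta(\gamma)_{jk}\neq0$, the identities
$$\rho_s(\varphi\gamma)_{jk}=\frac{g_{s,j}}{g_{s,k}}\rho_s(\gamma)_{jk},\qquad
\rho_s(\gamma)_{jk}=\frac{g_{s,j}}{g_{s,k}}\rho_s(\varphi^{-1}\gamma)_{jk}$$
bound $|g_{s,j}/g_{s,k}|$ from above and away from zero. By connectedness, a
subsequence of $g_s$ converges to an invertible diagonal $g$ with
$\eta\circ\varphi=g\eta g^{-1}$. So $\eta$, $V_1$ and $V_2$ are $S$-fixed.
Proposition \ref{prop1} is proved. \qed

\section{Proof of Proposition \ref{prop2}. The Action of the Braid Group on
Extensions}\label{EXT}

Suppose that the orbit of $\eta$ is finite. Let $N_k$ be the rank of $V_k$, and let
$I_k$ be the set of {\it finite} poles at which $V_k$ is non-scalar. If $N_k=1$,
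then $I_k$ is empty. If $N_k\geq2$, then $V_k$ is non-scalar at $\infty$ and
irreducible, so $I_k$ has exactly two elements.

\subsection{Twists}

A {\it standard system} $(\delta_1,\dots,\delta_n)$ is the image of
$(\gamma_1,\dots,\gamma_n)$ under a braid. Its product is $\gamma_\infty^{-1}$, and
its loops may encircle the poles in any prescribed order. Given such a system and
an index $j$, put $g=\delta_j\delta_{j+1}$. The {\it twist} $T$ is the automorphism
$$\delta_j\mapsto g\delta_jg^{-1},\qquad\delta_{j+1}\mapsto g\delta_{j+1}g^{-1},
\qquad\delta_l\mapsto\delta_l\quad(l\neq j,j+1).$$
Its {\it pair} is the set of the two poles encircled by $\delta_j$ and
$\delta_{j+1}$. The twists generate $P_n$. The abelianization of $P_n$ is free on
the pairs, and the class of a twist is its pair. The full twist
$\Delta:\gamma\mapsto\gamma_\infty^{-1}\gamma\gamma_\infty$ is a product of twists,
one for each pair.

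Let $\ell_k:P_n\to\Z$ be the coefficient of the pair $I_k$, with $\ell_k=0$ if
$N_k=1$. Put $d_k(\varphi)=V_k(\gamma_\infty)^{-\ell_k(\varphi)}$. Then
\begin{equation}\label{dk}
V_k\circ\varphi=d_k(\varphi)\,V_k\,d_k(\varphi)^{-1}.
\end{equation}
It suffices to check this for twists. If the pair of $T$ is not $I_k$, one of
$V_k(\delta_j)$, $V_k(\delta_{j+1})$ is scalar, so $V_k\circ T=V_k$. If the pair is
$I_k$, all other $V_k(\delta_l)$ are scalar, and $V_k(g)$ is a scalar multiple of
$V_k(\gamma_\infty)^{-1}$.

Let $Z$ be the vector space of all functions $b'$ on $\F$ such that
$b'(\gamma_\infty)=0$ and (\ref{eta}), with $b'$ in place of $b$, is a
representation. Since the product of a standard system is $\gamma_\infty^{-1}$:

\smallskip
$(*)$ {\it An element of $Z$ which vanishes on all but at most one loop of a
standard system is zero.}
\smallskip

\noindent By (\ref{dk}), $P_n$ acts linearly on $Z$, on the right, by
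$$R(\varphi)b'=d_1(\varphi)^{-1}\,(b'\circ\varphi)\,d_2(\varphi).$$
If $\eta\circ\varphi\simeq\eta$, then $R(\varphi)b\in\C b$. Indeed, a matrix
conjugating the extensions defined by $b$ and $R(\varphi)b$ commutes with
$\eta(\gamma_\infty)$. So it is diagonal, and by Schur's lemma it is scalar on each
block. Hence the line $\C b$ has a finite orbit.

\subsection{The eigenvalues of a twist}

Let $\Lambda\subset\C^*$ be the group generated by all the $\lambda_{i,a}$, and
$\Lambda_0$ the subgroup generated by those with $i\neq\infty$. By (\ref{rel}) and
the form of $\alpha,\beta$ at $\infty$, the group $\Lambda$ is torsion-free, and
\begin{equation}\label{quot}
\Lambda/\Lambda_0\simeq\frac{\Z^{N_1}}{\Z(1,\dots,1)}\oplus
\frac{\Z^{N_2}}{\Z(1,\dots,1)} .
\end{equation}
The basis vectors of $\Z^{N_k}$ correspond to the eigenvalues of
$V_k(\gamma_\infty)$.

For a twist $T$, let $Z_T$ be the subspace of those $b'$ with $b'(\delta_l)=0$ for
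all $l\neq j,j+1$. Write $d_k=d_k(T)$. For $l\neq j,j+1$,
$$(R(T)b')(\delta_l)=d_1^{-1}b'(\delta_l)\,d_2 .$$
So $Z_T$ is invariant, and the eigenvalues of $R(T)$ on $Z/Z_T$ have the form
\begin{equation}\label{eig}
\mu_1^{\ell_1(T)}\mu_2^{-\ell_2(T)},\qquad
\mu_k\hbox{ an eigenvalue of }V_k(\gamma_\infty).
\end{equation}
An element $b'\in Z_T$ satisfies $b'(g)=0$, and by $(*)$ it is determined by
$b'(\delta_j)$. For such an element,
$$(R(T)b')(\delta_j)=\bigl(d_1^{-1}V_1(g)\bigr)\,b'(\delta_j)\,
\bigl(d_2^{-1}V_2(g)\bigr)^{-1}.$$
In both cases in the proof of (\ref{dk}), the matrix $d_k^{-1}V_k(g)$ has its
eigenvalues in $\Lambda_0$. So the eigenvalues of $R(T)$ on $Z_T$ lie in
$\Lambda_0$.

For some $q\geq1$ we have $R(T)^qb=cb$ with $c\neq0$. The minimal polynomial of
$R(T)$ at the vector $b$ divides $X^q-c$. Its roots are thus simple, and their
ratios are roots of unity. They all lie in the torsion-free group $\Lambda$, so
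there is only one root. Hence $b$ is an eigenvector of every twist, and
$$R(\varphi)b=\chi(\varphi)\,b$$
for a character $\chi:P_n\to\Lambda$.

\begin{lemma}\label{van}
If $N_k\geq2$, then $b\in Z_T$ for every twist $T$ with pair $I_k$.
\end{lemma}

\pf For $r=1,2$, the matrix $d_r(\Delta)^{-1}V_r(\gamma_\infty)^{-1}$ is the
identity if $N_r\geq2$, and is a number in $\Lambda_0$ if $N_r=1$. Therefore
$\chi(\Delta)\in\Lambda_0$.

Let $\chi_k$ be the component of $\chi$ in the $k$-th summand of (\ref{quot}). By
the list of eigenvalues, $\chi_k$ vanishes on the twists whose pair is not $I_k$.
Since $\chi_k(\Delta)=0$, it also vanishes on those whose pair is $I_k$. Suppose
that $b\notin Z_T$ for such a twist. Then $\chi(T)$ has the form (\ref{eig}) with
$\ell_k(T)=1$. So $\pm\chi_k(T)$ is the class of a basis vector, which is non-zero
for $N_k\geq2$. This is a contradiction. \qed

\subsection{Conclusion}

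$\diamond$ {\bf Case $N_1,N_2\geq2$ and $I_1\neq I_2$.} Choose a standard system in
which the two poles of $I_1$ are adjacent, and so are those of $I_2$. (A common
pole is placed between the other two.) By Lemma \ref{van}, $b$ vanishes on every
loop except possibly the one around the common pole. By $(*)$, $b=0$, a
contradiction.

\medskip
$\diamond$ {\bf Case where $I_1\cup I_2$ has two elements.} Choose a standard system
in which $\delta_1,\delta_2$ encircle these two poles. By Lemma \ref{van},
$b(\delta_l)=0$ for $l\geq3$. So $\eta(\delta_3)={\rm diag}(c_1I,c_2I)$, and
$c_1\neq c_2$ since this matrix is not scalar. Apply Lemma \ref{van} also to the
standard system
$$(\delta_1\delta_3\delta_1^{-1},\ \delta_1,\ \delta_3^{-1}\delta_2\delta_3,\
\delta_4,\dots,\delta_n).$$
It gives $b(\delta_1\delta_3\delta_1^{-1})=0$, that is,
$\eta(\delta_1\delta_3\delta_1^{-1})=\eta(\delta_3)$. Thus $\eta(\delta_1)$
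commutes with ${\rm diag}(c_1I,c_2I)$, so $b(\delta_1)=0$. By $(*)$, $b=0$, a
contradiction.

\medskip
$\diamond$ {\bf Case $N_1=N_2=1$} (compare \cite{CM}). Each $\eta(\gamma_i)$ has one
eigenline $L_i$ other than the invariant line, and $b(\gamma_i)=0$ exactly when
$L_i=L_\infty$. Suppose that $L_j\neq L_{j+1}$, and let $T$ be the twist of
$\gamma_j,\gamma_{j+1}$. If $b\notin Z_T$, then $\chi(T)=1$ by (\ref{eig}), so
$\eta\circ T=\eta$. Then $\eta(\gamma_j)$ and $\eta(\gamma_{j+1})$ commute, and
$L_j=L_{j+1}$. Hence $b\in Z_T$, and $(*)$ gives
$$L_j\neq L_{j+1}\quad\Longrightarrow\quad\{i:L_i\neq L_\infty\}=\{j,j+1\}.$$
Such an index $j$ exists, since $\eta$ does not split. As $n\geq3$, one of
$j-1$, $j+1$ is then another such index. It gives a different set on the right, a
contradiction.

\medskip
These cases are exhaustive, and Proposition \ref{prop2} is proved. \qed

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{END}

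\noindent{\it PROOF of Theorem \ref{teo1}:} The case $N=1$ is trivial, so let
$N\geq2$. A finite pole with scalar $M_i$ can be removed. Indeed, multiplication by
a character makes $M_i=I$, and forgetting a strand maps $P_n$ onto $P_{n-1}$. This
preserves genericity and the size of the orbit. So we may assume that no $M_i$ is
scalar. If $n=2$, the group $P_2$ acts by inner automorphisms and the orbit is a
point.

Suppose that there is a finite orbit with $n\geq3$, and take one with $N$ minimal.
Proposition \ref{prop1}, for the class (a), gives $\eta$ of the same type with a
finite orbit. The blocks $V_1$, $V_2$ are generic, have finite orbits, and have
rank less than $N$. By minimality, each is non-scalar at no more than three poles.
This contradicts Proposition \ref{prop2}. \qed

\noindent{\it PROOF of Theorem \ref{teo2}:} Take a counterexample with $N\geq2$
minimal. If $N\geq3$, apply Proposition \ref{prop1} for the class (b). One of
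$V_1$, $V_2$ has rank at least two, and it has simple spectrum at the same four
poles. This is a smaller counterexample. So $N=2$.

We use the following theorem of Loray, Pereira and Touzet \cite{LPT}. Let a
representation of the fundamental group of a quasi-projective manifold in
$SL_2(\C)$ be neither virtually abelian nor quasi-unipotent at infinity. Then its
projectivization factors through a morphism to an orbicurve.

We may assume that $\rho$ takes values in $SL_2(\C)$, that it is $S$-fixed, and
that $S$ is affine. Extend $\rho$ to $U_S$. The determinant of the extension is a
character of the free group $\pi_1(S)$, so it has a square root. Thus the extension
can be taken in $SL_2(\C)$.

The eigenvalues of a non-scalar $M_i$ are not roots of unity, so the extension is
not quasi-unipotent at infinity. It is not virtually abelian either. Otherwise the
infinite irreducible group $\rho(\F)$ would normalize a maximal torus. The elements
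of the normalizer outside the torus have order four, so all the $M_i$ would lie in
the torus, against irreducibility.

We obtain a morphism $f:U_S\to C$ to an orbicurve, through which the projective
monodromy factors. On each fibre it is non-constant, and it extends to a map
$f_\sigma:\PP^1\to\bar C\simeq\PP^1$ of compactified curves. A pole with non-scalar
$M_i$ is sent to a puncture of $C$ whose local monodromy has infinite order. Every
preimage of this puncture is a pole whose projective monodromy is conjugate to a
positive power of that element. Since the ratios of eigenvalues are
multiplicatively independent, there is only one preimage.

So $f_\sigma$ is totally ramified at the four given poles. The Riemann--Hurwitz
formula gives $4(\deg f_\sigma-1)\leq2\deg f_\sigma-2$, whence $\deg f_\sigma=1$.
The cross-ratio of the four poles is then a cross-ratio of four punctures of $C$.
It takes finitely many values, so it is constant on $S$. This is a contradiction.
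\qed

\section{Examples}\label{EX}

$\diamond$ For the sixth Painlev\'e equation the residues have eigenvalues
$\pm\theta_i/2$. Assumption \ref{hyp} says that
$1,\theta_0,\theta_t,\theta_1,\theta_\infty$ are linearly independent over $\Q$.
Here Theorem \ref{teo1} agrees with the list of \cite{LT}.

\medskip
\noindent$\diamond$ Let $N\geq2$ and $n\geq3$, and let all residues have simple
spectrum. Assumption \ref{hyp} holds, for instance, if the differences
$\theta_{i,a}-\theta_{i,1}$ are square roots of distinct primes. By Theorem
\ref{teo2}, every solution is transcendental along every algebraic curve on which
it is defined and on which some cross-ratio varies.

\medskip
\noindent$\diamond$ Theorem \ref{teo1} also applies to the four-pole types
$$(1^N),\ (1^N),\ (N-1,1),\ (N-1,1)\qquad\hbox{and}\qquad
(1^{2q}),\ (q,q),\ (q,q),\ (2q-1,1),$$
which underlie the Fuji--Suzuki--Tsuda and the Sasano systems.

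\medskip
\noindent{\bf Remark:} Neither the independence of the exponents nor the simple
spectrum at one pole can simply be omitted. All data with finite monodromy group
have finite orbit. The Jordan--Pochhammer systems have rank $n$ and multiplicities
$(n-1,1)$ at all $n+1$ poles. They exist with independent exponents, and they are
rigid \cite{Katz}, hence fixed by $P_n$.

\section{Appendix I: Analytic Dependence of the Monodromy on $s$}

Lemma \ref{anal} is proved here. Analytic dependence of harmonic metrics on the
weights was studied by Kim and Wilkin \cite{KW}. A direct proof is given because
our weights cross. The crossings cause no difficulty, since they occur between
mutually orthogonal graded pieces.

Fix $s_0\in(0,s_*)$. In this appendix $h=h_{s_0}$, and $f=(1+|x|^2)^{-1}$. Give
$\Sigma$ a conformal metric equal to $|dz|^2/|z|^2$ near each pole. Let $r$ be a
smooth function equal to $-\log|z|$ on these cylindrical ends. Then
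$|\Phi|=O(e^{-\epsilon r})$ for some $\epsilon\in(0,1)$. By elliptic regularity the
same holds for the covariant derivatives of $\Phi$. Since $F_h=-[\Phi,\Phi^*]$, the
Chern connection $\nabla$ converges exponentially to a flat unitary connection on
each end, in a graded unitary frame parallel along the rays.

Let $\cal V$ be the real bundle of $h$-self-adjoint, trace-free endomorphisms which
preserve the grading. On each end take the sections of $\cal V$ which are parallel
for the limit connection, and multiply them by a cut-off function. Let $K$ be the
finite-dimensional space they span. For small $\delta>0$ define, with Sobolev
spaces $H^k$,
$$X_1=e^{-\delta r}H^4({\cal V})\oplus K,\qquad X_0=e^{-\delta r}H^2({\cal V}).$$

We look for $h_s$ in the form $hg$, where $g=e^uf^{(s-s_0)Q}$ and $u\in X_1$. The
endomorphism $Q$ is $\nabla$-parallel and commutes with $u$. So the equation in
(H1) becomes ${\cal N}(u,s)=0$, where
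\begin{align*}
{\cal N}(u,s)=\sqrt{-1}*e^{u/2}\Bigl\{&F_h+\bar\partial(e^{-u}\partial_he^u)\\
&+(s-s_0)Q\,\bar\partial\partial\log f+[\Phi,g^{-1}\Phi^*g]\Bigr\}e^{-u/2}.
\end{align*}
This expression is trace-free, graded and $h$-self-adjoint, so it is a section of
$\cal V$.

The first and third terms in the braces decay exponentially. The second belongs to
$e^{-\delta r}H^2$, because $u$ is bounded, $\nabla u\in e^{-\delta r}H^3$, and
$H^2$ is an algebra. The last term is
$O(e^{-2(\epsilon-|s-s_0|)r})$, and it depends on $s$ only through the factor
$f^{s-s_0}$. The exponential series of this factor converges in the weighted norm
for small $|s-s_0|$, since $r^ke^{-\epsilon r}\leq k!\,\epsilon^{-k}$. Hence
$\cal N$ is a real analytic map from a neighbourhood of $(0,s_0)$ in
$X_1\times{\bf R}$ to $X_0$, and ${\cal N}(0,s_0)=0$.

Its derivative in $u$ at this point is
$${\cal L}u=\sqrt{-1}*\bigl(\bar\partial\partial_hu+[\Phi,[\Phi^*,u]]\bigr).$$
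This operator is formally self-adjoint and equals $\frac12\nabla^*\nabla$ up to
exponentially small terms. On the ends, the solutions of the limit equation
belonging to the indicial root $0$ are $k_0+k_1r$, with $k_0,k_1$ parallel. By
\cite{LM}, for small $\delta$ the operator is Fredholm for the weights
$e^{\mp\delta r}$, and the two indices differ by $2\dim K$. By duality they are
opposite. So the index on $e^{-\delta r}H^4$ is $-\dim K$, and
${\cal L}:X_1\to X_0$ has index zero.

Let $u\in X_1$ and ${\cal L}u=0$. Since $u$ is bounded and $\nabla u$ decays,
integration by parts gives $\bar\partial u=0$ and $[\Phi,u]=0$. As $u$ is
self-adjoint, it is $D_{s_0}$-parallel. By irreducibility it is scalar, and so
$u=0$. Thus $\cal L$ is an isomorphism.

The analytic implicit function theorem gives a real analytic solution
$s\mapsto u(s)\in X_1$ near $s_0$. Since $u(s)$ is bounded, $hg$ is adapted to
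$E(s)$. By (H1) it equals $h_s$ up to a constant. The coefficients of $D_s$ are
therefore real analytic in $s$, with values in continuous functions on compact
subsets of $\Sigma$. So the parallel transport along any loop is real analytic in
$s$. \qed

\section{Appendix II: From Generic Exponents to a Zariski Open Set}

Lemma \ref{open} is proved here. The argument compares the algebraic structures on
exponents and on eigenvalues, as Simpson \cite{Sim2} and Budur and Wang \cite{BW}
do for jump loci.

Write ${\bf e}(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. Let $\Theta$ be the set of
complex vectors $\theta=(\theta_{i,a})$ such that $\Rel({\bf e}(\theta))=\Z m$ and
such that, for some $S\in\cal C$, there is an $S$-fixed representation of type $m$
with eigenvalues ${\bf e}(\theta)$. By hypothesis and Lemma \ref{gen}, $\Theta$ is
not empty. Let $\tau$ be a field automorphism of $\C$.

\medskip
$\diamond$ {\it The set ${\bf e}(\Theta)$ is $\tau$-invariant.} It suffices to apply
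$\tau$ to the entries of the monodromy matrices.

\medskip
$\diamond$ {\it The set $\Theta$ is $\tau$-invariant.} By Lemma \ref{ext} and
\cite{De1}, an $S$-fixed representation with eigenvalues ${\bf e}(\theta)$ comes
from an algebraic flat connection on $U_S$ with regular singularities. At the
$i$-th pole of a fibre, it is isomorphic over $\C((z))$ to a sum of the connections
$d-\theta_{i,a}\,dz/z$, with multiplicities $m_{i,a}$. Its conjugate by $\tau$ is a
connection of the same kind on $U_{S^\tau}$, with exponents $\tau(\theta)$. The
lattice $\{k:k\cdot\theta\in\Z\}$ is unchanged, and $S^\tau\in\cal C$. So
$\tau(\theta)\in\Theta$.

\medskip
Let $q$ be the largest of all the transcendence degrees of the fields $\Q(\theta)$
and $\Q({\bf e}(\theta))$, for $\theta\in\Theta$. We claim that there are
irreducible varieties $\cal A$ and $\cal B$ over $\bar\Q$, both of dimension $q$,
such that ${\bf e}({\cal A})\subset{\cal B}\subset\T_m$ and a very general point of
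$\cal A$ lies in $\Theta$.

Suppose first that $\Q(\theta)$ attains $q$, and let $\cal A$ be the Zariski closure
of $\theta$ over $\bar\Q$. The generic points of $\cal A$ over $\bar\Q$ are
conjugate to $\theta$, so they lie in $\Theta$. Each is mapped by $\bf e$ into one
of the countably many irreducible $\bar\Q$-subvarieties of $\T_m$ of dimension at
most $q$. By Baire's theorem one of these, $\cal B$, contains ${\bf e}({\cal A})$.
It has dimension $q$.

Suppose next that $\Q({\bf e}(\theta))$ attains $q$, and let $\cal B$ be the Zariski
closure of ${\bf e}(\theta)$ over $\bar\Q$. Let $\tilde{\cal B}$ be an irreducible
analytic component of ${\bf e}^{-1}({\cal B})$. Its points over generic points of
$\cal B$ lie in $\Theta$. By Baire's theorem again, $\tilde{\cal B}$ is contained in
an irreducible $\bar\Q$-variety $\cal A$ of dimension at most $q$. Comparing
dimensions gives ${\cal A}=\tilde{\cal B}$. The claim is proved.

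Now $\cal B$ is the Zariski closure of ${\bf e}({\cal A})$. By Ax's theorem
\cite{Ax}, the Zariski closure of the exponential image of an irreducible algebraic
variety is a coset of a subtorus. Let $\lambda^k$ be a character which is constant
on $\cal B$. Then $k\cdot\theta$ has a constant value $a$ on $\cal A$, and both $a$
and ${\bf e}(a)$ are algebraic numbers. By the Gelfond--Schneider theorem, $a$ is
rational. Since $\cal A$ meets $\Theta$, it follows that $k\in\Z m$. Therefore
${\cal B}=\T_m$.

So ${\bf e}(\Theta)$ contains a generic point of $\T_m$ over $\bar\Q$. Let $S$ be a
base which belongs to this point. The group $\Gamma_S$ is finitely generated. Hence
the eigenvalues of the $S$-fixed representations of type $m$ form a constructible
subset of $\T_m$, defined over $\Q$. It contains a generic point, so it contains a
non-empty Zariski open set. \qed

\end{document}
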